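\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{Real Deformations and Isotopy Types of Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the deformation class of a real projective hypersurface, viewed as an abstract polarized real variety, does not determine the position of its real locus. This happens in every composite degree $d\ge 6$ and every dimension at least two. Any two diffeomorphic closed surfaces in $\R^3$, however nested, linked or knotted, are isotopic to the real loci of deformation equivalent surfaces in $\bP^3$. For large $d$ divisible by $3$, a single deformation class of hypersurfaces in $\bP^m$ contains $\exp(cd^m)$ isotopy types.
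\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper compares two classifications of smooth real hypersurfaces $X\subset\bP^m$ of degree $d$. The first, which goes back to Hilbert's sixteenth problem, records the position of the real locus $\R X$ in $\RP^m$ up to isotopy. The second forgets the embedding and records the class of the polarized real variety $(X,\cO_X(1))$ under deformation. We refer to \cite{DK00,Kha05} for surveys of both. Deformation equivalent varieties have diffeomorphic real loci. The problem we consider is whether they must also have the same ambient topology: does the deformation class of $X$ determine the pair $(\RP^m,\R X)$?

In degree at most three the answer is yes, because a smooth polarized deformation of such a hypersurface is again a hypersurface.

For quartic surfaces this reason fails, since a quartic can be deformed to a double cover of a quadric. The answer is nevertheless still yes, by the work of Nikulin.

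\begin{theorem}[{\cite{Nik79}}]\label{thm:nikulin}
Up to real projective transformations and deformation through smooth real quartics, a smooth real quartic $X\subset\bP^3$ is determined by its homological type, that is, by the lattice $H^2(X(\C),\Z)$ with its hyperplane class and the action of complex conjugation.
\end{theorem}

No comparable classification is known for surfaces of higher degree. Deformations of abstract real surfaces into $\bP^3$ have been used to construct real loci with large Betti numbers, by Itenberg and Kharlamov \cite{IK96}, Bihan \cite{Bih03} and Renaudineau \cite{Ren15}. Kharlamov and Kulikov \cite{KK06} showed that the equivariant diffeomorphism type of a real surface need not determine its deformation class. These results concern the intrinsic topology of the variety. To our knowledge, no two deformation equivalent polarized hypersurfaces of dimension at least two were known to have different ambient topology.

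We give such pairs in every composite degree from six on.

\begin{theorem}\label{thm:composite}
Let $m\ge3$ and let $d\ge6$ be composite. There are deformation equivalent smooth real hypersurfaces $X,X'\subset\bP^m$ of degree $d$ such that the pairs $(\RP^m,\R X)$ and $(\RP^m,\R X')$ are not homeomorphic.
\end{theorem}

Our main result determines exactly which pairs of surfaces in $\R^3$ arise from a single deformation class. Surfaces are smooth, and need not be connected.

\begin{theorem}\label{thm:main}
For closed surfaces $\Sigma,\Sigma'\subset\R^3\subset\RP^3$, the following are equivalent.
\begin{enumerate}
\item $\Sigma$ and $\Sigma'$ are diffeomorphic.
\item There are deformation equivalent smooth real surfaces $X,X'\subset\bP^3$ with $\R X$ isotopic to $\Sigma$ and $\R X'$ isotopic to $\Sigma'$.
\end{enumerate}
In (2), the degree can be any number $4uv$ with $u$ and $v$ sufficiently large and $v$ odd.
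\end{theorem}

Both theorems come from the degeneration of $\bP^m$ to the cone over a hypersurface $Z$ of degree $b$. As Mori observed \cite[Example 4.3]{Mor75}, it carries hypersurfaces of degree $be$ to smooth $e$-sheeted covers of $Z$. We follow the real locus as the real parameter passes \emph{through} this degeneration. The abstract variety stays smooth, but its real locus comes out reflected in $\R Z$. By varying $Z$, we reduce Theorem \ref{thm:main} to a statement about reflections of surfaces in $\R^3$. We prove that statement by a compression argument in the manner of Fox's re-embedding theorem \cite{Fox48}.

\begin{remark}
We do not settle the problem in prime degree. A negative answer there would require a smooth limit of hypersurfaces that is not a hypersurface. Such limits do not exist for quintics of dimension at least three \cite{OS20}, so some restriction on the degree in Theorem \ref{thm:composite} is necessary.
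\end{remark}

The final section gives two applications.

\subsection{Applications to the number of isotopy types}
Orevkov and Kharlamov \cite{OK00} showed that real plane curves of degree $d$ have $\exp(cd^2)$ isotopy types. In higher dimension, the corresponding growth already occurs inside one deformation class.

\begin{theorem}\label{thm:count}
For each $m\ge3$ there is $c>0$ with the following property. If $e\ge3$ is odd and $b$ is sufficiently large in terms of $m$, then one deformation class contains at least $\exp(cb^m)$ smooth real hypersurfaces $X\subset\bP^m$ of degree $be$ whose pairs $(\RP^m,\R X)$ are pairwise non-homeomorphic.
\end{theorem}

\subsection{Applications to homological invariants}
Theorem \ref{thm:nikulin} does not extend to sextics, even in a much weaker form.

\begin{corollary}\label{cor:lattice}
For every composite $d\ge6$, neither the homological type of a smooth real surface $X\subset\bP^3$ of degree $d$ nor the equivariant diffeomorphism type of $X(\C)$ determines how the components of $\R X$ are nested.
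\end{corollary}

\section{Preliminaries}

\subsection{Deformations and chambers}
Fix $m\ge3$. We write $V_d$ for the space of real forms of degree $d$ in $x_0,\dots,x_m$, identify $\R^m$ with $\{x_0\ne0\}\subset\RP^m$, and put $Q=\sum x_i^2$. The real zero set of a form $F$ is $Z(F)\subset\RP^m$. A form $F$ of even degree $d$ defines a function $F/Q^{d/2}$ on $\RP^m$. We call these \emph{polynomial functions}. They are dense in $C^1(\RP^m)$ by the Weierstrass theorem.

\begin{definition}
A \emph{real deformation} is a proper holomorphic submersion onto a disc, with a relatively ample line bundle, together with a real structure on both that covers complex conjugation of the disc. \emph{Deformation equivalence} of polarized real varieties is the equivalence relation generated by being real fibers of one real deformation.
\end{definition}

Call $F\in V_d$ \emph{smooth} if its hypersurface has no complex singular point, and \emph{regular} if it has no real singular point. A \emph{chamber} is a connected component of the open set of regular forms. Forms in one chamber have isotopic zero sets. The following standard fact allows us to ignore non-real singularities.

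\begin{lemma}\label{lem:chamber}
If $d\ge3$, every chamber of $V_d$ contains smooth forms, and any two of them define deformation equivalent hypersurfaces.
\end{lemma}

\begin{proof}
Forms of degree $d\ge3$ separate first order jets at two distinct points. Hence, for a non-real point $p$, being singular at $p$ imposes $2(m+1)$ independent real conditions on $V_d$. The forms with a non-real singular point therefore make up a semialgebraic set of codimension at least two. Its complement in a chamber is nonempty and connected. A piecewise linear path of smooth forms is covered by finitely many real deformations.
\end{proof}

For regular forms of the same degree, write $F\approx F'$ if $F'$ or $-F'$ lies in the chamber of $F$. Write $F\sim F'$ if the smooth forms in their chambers define deformation equivalent hypersurfaces. Thus $\approx$ implies $\sim$. If $F\approx F'$ and $P,P'$ are positive definite forms of the same degree, then $FP\approx F'P'$, since the positive definite forms are a convex set. When $\deg F\le d$ are both even, we put
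\[ F^{[d]}=F\,Q^{(d-\deg F)/2}. \]

\begin{lemma}\label{lem:stable}
If $F,F'$ are regular forms of even degrees with isotopic zero sets, then $F^{[d]}\approx F'^{[d]}$ for all large even $d$.
\end{lemma}

\begin{proof}
View $F,F'$ as functions, and transport $F$ by an ambient isotopy until its zero set is $Z(F')$. The ratio of the two functions is then continuous and nowhere zero, so it has constant sign. Linear interpolation completes a path from $F$ to $\pm F'$ through smooth functions having $0$ as a regular value. This condition is open in $C^1$. We may therefore replace the path by a polygonal one whose vertices are polynomial functions. It lies in $V_d$ for all large even $d$.
\end{proof}

\subsection{Small spheres}
Let $A\subset\R^m$ be finite. A form $N\ge0$ of even degree $k$ \emph{vanishes simply on $A$} if $Z(N)=A$ and its Hessian in the chart $x_0=1$ is positive definite at each point of $A$. We then put
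\[ N^\eps=N-\eps Q^{k/2}. \]
For example, $N_q=\sum_{i\ge1}(x_i-q_ix_0)^2$ vanishes simply on $\{q\}$.

\begin{lemma}\label{lem:bubbles}
Let $G$ be regular, and let $N$ vanish simply on a set $A$ disjoint from $Z(G)$.
\begin{enumerate}
\item For small $\eps>0$, the form $GN^\eps$ is regular, and its zero set consists of $Z(G)$ and a small sphere around each point of $A$. Its chamber depends only on $G$, $A$ and $d=\deg GN$. We denote it by $[G;A]_d$.
\item If $N'$ vanishes simply on a set $A'$ disjoint from $A\cup Z(G)$, then $GN^\eps N'^{\eps'}$ lies in $[G;A\cup A']_{\deg GNN'}$ for all small $\eps,\eps'>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take disjoint closed round balls that are centered at the points of $A$ and miss $Z(G)$. Consider the forms $M$ of degree $\deg N$ that are positive outside the interiors of the balls, have positive definite Hessian on the balls, and are negative at the centers. They form a convex set. For each of them, $GM$ is regular and has the stated zero set. Given two choices of $N$, take the balls so small that both Hessians are positive definite on them. Both forms $N^\eps$ then lie in this convex set for small $\eps$. This proves (1). The same argument, applied to $NN'$ and its perturbation $N^\eps N'^{\eps'}$, proves (2).
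\end{proof}

\section{A reflection construction in families}

Let $b,e\ge2$, let $g\in V_b$ be regular, and let
\[ \Phi(x,y)=y^e+f_1(x)y^{e-1}+\dots+f_e(x),\qquad f_j\in V_{jb}. \]
Mori's family is
\begin{equation}\label{eq:family}
X_t=\{\Phi(x,y)=0,\ g(x)=ty\}\subset\bP(1,\dots,1,b).
\end{equation}
The equation $g=ty$ defines a copy of $\bP^m$ for $t\ne0$, and the cone over $\{g=0\}$ for $t=0$. Since $\Phi$ is monic, $X_t$ misses the vertex. It therefore lies in the total space of $\cO_{\bP^m}(b)$ and is finite over $\bP^m$. For $t\ne0$ it is the hypersurface of degree $be$ defined by
\[ F_t=t^e\,\Phi(x,g/t)=g^e+tf_1g^{e-1}+\dots+t^ef_e. \]
We call $X_t$ regular if its two equations have independent differentials at each of its real points. By compactness, if $X_0$ is regular then so is $X_t$ for all small real $t$.

\begin{proposition}\label{prop:wall}
Let $t>0$. If $X_s$ is regular for all $s\in[-t,t]$, then $F_t\sim F_{-t}$.
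\end{proposition}

\begin{proof}
By compactness, the hypothesis holds for all real data $(g',\Phi')$ in a convex neighborhood of $(g,\Phi)$. By Bertini's theorem and the Zariski density of this neighborhood, we can choose such data with $X'_0$ smooth over $\C$. The family $X'_s$ is then proper and smooth over a small disc. The pullback of $\cO(1)$ is real and relatively ample, so this is a real deformation. For small $s>0$ we obtain
\[ F_t\approx F'_t\approx F'_s\sim F'_{-s}\approx F'_{-t}\approx F_{-t}.\qedhere \]
\end{proof}

We next describe the real loci when $b$ is even. Trivialize $\cO(b)$ over $\RP^m$ by $Q^{b/2}$, so that $g$ and the $f_j$ are functions, and put $S=Z(g)$. Then $\R X_0\subset S\times\R$. Identify a neighborhood of $S$ in $\RP^m$ with $S\times(-\eta,\eta)$ so that $g$ is the second coordinate.

\begin{lemma}\label{lem:locus}
Suppose that $b$ is even and $X_0$ is regular. For small $t\neq0$, the set $Z(F_t)$ is isotopic to the image of $\R X_0$ under $(p,y)\mapsto(p,ty)$.
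\end{lemma}

\begin{proof}
The real roots $y$ of $\Phi$ are uniformly bounded, so $Z(F_t)$ lies in the chosen neighborhood for small $t$. In the coordinates $(p,y)$ with $y=g/t$, its equation is $\Phi((p,ty),y)=0$. On bounded sets this converges in $C^1$ to the regular equation of $\R X_0$.
\end{proof}

Changing the sign of $t$ thus reflects the real locus in $S$. We give this operation a name.

\begin{definition}
Let $S\subset\R^m$ be a closed smooth hypersurface, let $S\times[-1,1]\subset\R^m$ be a collar, and let $\Sigma$ be a closed smooth hypersurface in its interior. Suppose that the mod $2$ intersection number of $\Sigma$ with $\{p\}\times[-1,1]$ is the same for all $p\in S$. The image of $\Sigma$ under $(p,y)\mapsto(p,-y)$ is a \emph{flip} of $\Sigma$, and this number is the \emph{parity} of the flip.
\end{definition}

The condition on intersection numbers is automatic if $S$ is connected. The next result realizes every flip algebraically. It combines Proposition \ref{prop:wall} with approximation as in Seifert \cite{Sei36}.

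\begin{theorem}\label{thm:flip}
Let $\Sigma'$ be a flip of $\Sigma$ of parity $\kappa$. There are regular forms $F,F'$ of even degree, with zero sets isotopic to $\Sigma,\Sigma'$, such that
\[ F^{[be]}\sim F'^{[be]} \]
for all sufficiently large $b$ and $e$ with $b$ even and $e\equiv\kappa\pmod 2$.
\end{theorem}

\begin{proof}
Approximate a defining function of $S$ on $\RP^m$ by a polynomial function $g$. After an isotopy we may assume that $S=Z(g)$. By uniqueness of collars, we may also assume that the collar is the one defined by $g$, up to rescaling its second coordinate. Here we may have to reverse that coordinate on some components, which does not change the flip.

Choose a smooth function $h$ on $S\times\R$ with regular zero set $\Sigma$ and with $h>0$ for $y\ge1$. For $y\le-1$ its sign is $(-1)^\kappa$. Approximate $h$ in $C^1$ on $S\times[-2,2]$ by a polynomial $h_1$ in $y$ whose coefficients are polynomial functions. For large $e_0\equiv\kappa\pmod2$, consider
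\[ h_1+(2y/3)^{e_0}. \]
For $|y|\le1$ it is $C^1$-close to $h_1$. For $1\le|y|\le2$ its two terms have the same sign. For $|y|\ge2$ the second term dominates. Hence the monic polynomial $\Phi=y^{e_0}+(3/2)^{e_0}h_1$ has a regular zero set in $S\times\R$, isotopic to $\Sigma$.

For every large even $b$, the function $g$ and the coefficient of $y^{e_0-j}$ in $\Phi$ are represented by forms of degrees $b$ and $jb$. They define a family \eqref{eq:family} whose real points, and their regularity, do not depend on $b$. Fix a small $t>0$, and let $F,F'$ be forms representing the functions $\Phi(x,g/t)$ and $\Phi(x,-g/t)$. By Lemma \ref{lem:locus}, their zero sets are isotopic to $\Sigma$ and $\Sigma'$.

For $e=e_0+2k$, apply Proposition \ref{prop:wall} to $\Phi\cdot(y^2+Q^b)^k$. The new factor has no real zeros. It therefore preserves regularity, and it multiplies the forms for $\pm t$ by positive definite forms. This gives $F^{[be]}\sim F'^{[be]}$.
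\end{proof}

For the simplest flip we need exact control of the degree.

\begin{proposition}\label{prop:cross}
Let $G$ be a regular form of degree $b\ge2$, and let $e\ge3$ be odd. For any two points $q,q'\in\R^m\setminus Z(G)$,
\[ [G;\{q\}]_{be}\sim[G;\{q'\}]_{be}. \]
\end{proposition}

\begin{proof}
The form $N_q$ depends continuously on $q$, so $[G;\{q\}]_{be}$ depends only on the component of $\R^m\setminus Z(G)$ containing $q$. It is therefore enough to compare the two sides of $Z(G)$ near a point $p\in Z(G)\cap\R^m$. Put $g=G$ and
\[ \Psi=(y-x_0^b)^2+N_pQ^{b-1}-\eps Q^b,\qquad \Phi=y\,\Psi\,(y^2+Q^b)^{(e-3)/2}. \]

Work in the chart $x_0=1$, with local coordinates $(u,v)\in\R^{m-1}\times\R$ centered at $p$ such that $v=G$. Let $\psi_t(u,y)$ be the value of $\Psi/Q^b$ at $v=ty$. The function $\psi_0+\eps$ does not depend on $\eps$, and has a nondegenerate minimum equal to $0$ at $(0,1)$. Choose a closed box $K\subset\{y>0\}$ around $(0,1)$ on which its Hessian is positive definite.

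If $\eps$ is small, every real point with $\Psi\le0$ has $x$ near $p$ and $y$ near $1$, so it has $(u,y)$ in the interior of $K$. Fix such an $\eps$. For all small $t$, including $t=0$, the function $\psi_t$ has positive definite Hessian on $K$ and is negative at $(0,1)$. It follows that $X_t$ is regular for all small $t$. Proposition \ref{prop:wall} gives $F_t\sim F_{-t}$.

It remains to identify the two chambers. Up to a positive definite factor, $F_t$ equals $GH_t$, where $H_t=t^2\Psi(x,G/t)$. On $\{H_t\le0\}$ the function $H_t/Q^b$ is $t^2\psi_t$. It has just one critical point $q_t$ there, a nondegenerate minimum, with some value $-\mu<0$. So $N=H_t+\mu Q^b$ vanishes simply on $\{q_t\}$, and $GN^s$ is regular for $0<s\le\mu$. Hence $F_t\in[G;\{q_t\}]_{be}$. Since $y>0$ on $K$, the sign of $G(q_t)$ is that of $t$. Thus $q_t$ and $q_{-t}$ lie on opposite sides of $Z(G)$ near $p$.
\end{proof}

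\section{Flips of surfaces in $\R^3$}

In this section we prove Theorem \ref{thm:main}. Call two closed surfaces in $\R^3$ \emph{flip equivalent} if they are related by a finite sequence of isotopies and flips. We will show that diffeomorphic surfaces are flip equivalent. We first obtain some basic operations from flips.

\begin{lemma}\label{lem:basic}
Let $\Sigma\subset\R^3$ be a closed surface.
\begin{enumerate}
\item Suppose that $\Sigma$ lies in the interior of a product neighborhood $R\times[-1,1]$ of a compact connected surface $R\subset\R^3$ with nonempty boundary. Then $\Sigma$ is flip equivalent to its image under $(p,y)\mapsto(p,-y)$.
\item If a diffeomorphism $\theta$ of $S^3=\R^3\cup\{\infty\}$ maps $\Sigma$ into $\R^3$, then $\theta(\Sigma)$ is flip equivalent to $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compress both surfaces by an isotopy into $R\times[-\delta,\delta]$ with $\delta$ small. Let $S$ be the boundary of $R\times[0,1/2]$, with its corners rounded away from $\Sigma$. It is connected, and it has a collar which agrees with the given product structure near the two surfaces. The reflection is a flip along $S$. Taking $R$ to be a large flat disc, we see in particular that $\Sigma$ is flip equivalent to its mirror image.

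For (2), we may assume that $p=\theta^{-1}(\infty)\ne\infty$, after changing $\theta$ away from $\Sigma$. The surface $\Sigma$ lies in a shell $r^{-1}<|x-p|<r$. So the inversion $\iota$ in the unit sphere about $p$ acts on it by a flip. The map $\theta\circ\iota$ restricts to a diffeomorphism of $\R^3$, which is isotopic to the identity or to a reflection.
\end{proof}

By (2), flip equivalence is well defined for surfaces in $S^3$, and is invariant under diffeomorphisms of $S^3$.

We now fix a model for passing one solid tube through another. Attach two bands with interlaced feet to a disc in the plane $z=0$, so that the bands cross exactly once. Let $h\ge0$ be a smooth function on this immersed surface, supported in the second band away from its feet, and equal to $3$ near the crossing. Its graph is an embedded surface $R$. Let $H$ be the thickening of $R$ given by $|z-h|\le1$, and define an embedding
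\[ \gamma\colon H\to\R^3,\qquad \gamma(x,y,z)=(x,y,z-2h). \]
This map moves the second band from above the first to below it, and fixes the rest of $H$.

The set $H$ is a ball with two $1$-handles. In the complementary ball of $S^3$ these handles form a tangle with one crossing. Hence the closure of $S^3\setminus H$ is a handlebody.

\begin{definition}
Let $\theta$ be a diffeomorphism of $S^3$ such that $\Sigma$ lies in the interior of $\theta(H)$. We say that $\theta\gamma\theta^{-1}(\Sigma)$ is obtained from $\Sigma$ by a \emph{crossing move}.
\end{definition}

\begin{lemma}\label{lem:moves}
Crossing moves have the following properties.
\begin{enumerate}
\item They preserve the flip equivalence class.
\item Let $\alpha$ be an arc meeting $\Sigma$ only in its endpoints. After an isotopy of $\alpha$ that fixes $\Sigma$, any crossing move of $\Sigma$ extends to a neighborhood of $\Sigma\cup\alpha$.
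\item Suppose that $\Sigma$ lies in a disjoint union $U$ of handlebodies. A sequence of isotopies and crossing moves re-embeds $U$ as a union of unknotted handlebodies lying in disjoint balls.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\gamma$ is the reflection $z\mapsto2h-z$ of $H$ in $R$, followed by the reflection $z\mapsto-z$ of $\R^3$. So (1) follows from Lemma \ref{lem:basic}.

For (2), the closure of $S^3\setminus\theta(H)$ is a regular neighborhood of a graph, and is disjoint from $\Sigma$. By general position $\alpha$ misses that graph. It can then be pushed out of the neighborhood, into the interior of $\theta(H)$.

For (3), use an isotopy to make $U$ a thin regular neighborhood of a disjoint union $\Gamma$ of wedges of circles. Finitely many crossing changes turn $\Gamma$ into a planar graph whose components lie in disjoint balls. A small ball around one crossing meets $U$ in two solid cylinders. Choose $\theta$ so that $\theta(H)$ is the complementary ball together with slight enlargements of these cylinders, matching the crossing with that of the model. The corresponding crossing move re-embeds $U$ as a regular neighborhood of the changed graph.
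\end{proof}

Call a surface in $S^3$ \emph{standard} if it is isotopic to a union of disjoint round spheres with small unknotted handles attached, the handles lying in disjoint small balls. The spheres may be nested.

\begin{proposition}\label{prop:standard}
Every closed surface $\Sigma\subset S^3$ can be made standard by isotopies and crossing moves.
\end{proposition}

\begin{proof}
We use induction on the sum of the squares of the genera of the components. If all components are spheres, $\Sigma$ is standard by Alexander's theorem.

Otherwise $\Sigma$ has a compressing disc whose interior is disjoint from $\Sigma$. Indeed, if it had none, the loop theorem \cite[Chapter 4]{Hem76} would show that each component is $\pi_1$-injective in both adjacent regions. By van Kampen's theorem, it would then be $\pi_1$-injective in $S^3$, which is impossible for a component of positive genus.

Compressing gives a surface $\Sigma_0$ with a smaller sum of squares. We recover $\Sigma$ from $\Sigma_0$ by attaching a thin tube along an arc $\alpha$. By induction $\Sigma_0$ can be made standard, and by Lemma \ref{lem:moves}(2) the tube can be carried along. We may thus assume that $\Sigma_0$ is standard.

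Let $W$ be the component of $S^3\setminus\Sigma_0$ containing the interior of $\alpha$. Then $S^3\setminus W$ is a disjoint union of handlebodies. In each of them, the components of $\Sigma_0$ other than its boundary form a standard surface contained in an interior ball. Let $U$ be the union of these handlebodies and a solid tube along $\alpha$. It is again a disjoint union of handlebodies, and $\Sigma$ consists of $\partial U$ and the standard surfaces in the interior balls.

Apply Lemma \ref{lem:moves}(3). The components of $\partial U$ become unknotted and lie in disjoint balls. The other components still form standard surfaces in disjoint balls inside $U$. The resulting surface is standard.
\end{proof}

\begin{theorem}\label{thm:topology}
Diffeomorphic closed surfaces in $\R^3$ are flip equivalent.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:standard} and Lemma \ref{lem:moves}(1), we may assume that $\Sigma\subset\R^3$ is a union of round spheres with small unknotted handles.

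Suppose that some of the spheres are nested. Choose an innermost component $T$ that is enclosed by another component. Shrink $T$ and move it into a small ball lying just inside the component that immediately encloses it. Now flip along $S=\Sigma\setminus T$. This is allowed, because the intersection number is odd over every component of $S$. The flip fixes $S$ and replaces $T$ by an unknotted surface of the same genus on the other side. The sum of the nesting depths drops by one.

Repeating this, we reach a union of unknotted surfaces in disjoint balls. Its isotopy type is determined by the genera of its components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The real locus of a real deformation is a proper submersion over an interval, so (2) implies (1).

Conversely, Theorem \ref{thm:topology} gives surfaces $\Sigma=\Sigma_0,\Sigma_1,\dots,\Sigma_r=\Sigma'$, each of which is a flip of the previous one up to isotopy. We may assume that $r\ge1$, since a surface is its own flip along itself. Theorem \ref{thm:flip} provides forms $F_i,F_i'$ whose zero sets are isotopic to $\Sigma_{i-1},\Sigma_i$.

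Let $d=4uv$ with $u,v$ large and $v$ odd. For a flip of odd parity take $(b,e)=(4u,v)$, and for a flip of even parity take $(b,e)=(2u,2v)$. In both cases $F_i^{[d]}\sim F_i'^{[d]}$. By Lemma \ref{lem:stable}, we also have $F_i'^{[d]}\approx F_{i+1}^{[d]}$. Hence $F_1^{[d]}\sim F_r'^{[d]}$. Smooth forms in these two chambers define the required surfaces.
\end{proof}

\section{Two examples}

The following examples prove Theorem \ref{thm:composite}. A round sphere in $\R^m$ divides $\RP^m$ into a ball and a piece that is not simply connected. A homeomorphism of pairs therefore preserves the nesting of such spheres. Put $\sigma=x_1^2+\dots+x_m^2-x_0^2$.

\begin{example}\label{ex:odd}
Let $d=be$ with $b\ge2$ and $e\ge3$ odd. Let $G=\sigma Q^{(b-2)/2}$ if $b$ is even, and $G=x_0\sigma Q^{(b-3)/2}$ if $b$ is odd. Apply Proposition \ref{prop:cross} with $q$ inside the unit sphere and $q'$ outside it. We obtain deformation equivalent hypersurfaces of degree $d$. Each real locus consists of two spheres, together with an $\RP^{m-1}$ if $d$ is odd. The spheres are nested in the first hypersurface and not in the second. The smallest case is a pair of sextic surfaces in $\bP^3$.
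\end{example}

\begin{example}\label{ex:even}
Let $d=2e$ with $e\ge4$ even. Choose $p\in Z(\sigma)$ and a small $\eps>0$, and put $g=\sigma$ and
\[ \Phi=(y^2-Q^2)\bigl((y-2Q)^2+QN_p-\eps Q^2\bigr)(y^2+Q^2)^{(e-4)/2}. \]
Then $X_0$ is regular. Its real locus consists of $Z(\sigma)\times\{\pm1\}$ and a small sphere around $(p,2)$. By Lemma \ref{lem:locus}, $Z(F_t)$ consists of two nested spheres and a third sphere. The third sphere lies outside both of the others for small $t>0$, and inside both for small $t<0$. By Proposition \ref{prop:wall}, $F_t\sim F_{-t}$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:composite}]
If $d$ has an odd prime factor $e$, then $d/e\ge2$ and Example \ref{ex:odd} applies. Otherwise $d\ge8$ is a power of two, and Example \ref{ex:even} applies.
\end{proof}

\section{Applications}

\subsection{The number of isotopy types in a deformation class}
As in \cite{OK00}, we distinguish real loci by their nesting forests. We construct one large forest of spheres and then distribute small spheres among its innermost balls.

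\begin{proof}[Proof of Theorem \ref{thm:count}]
Choose $k\ge1$ with $(m+1)2^{k+2}\le b<(m+1)2^{k+3}$, and put $B=2^m$ and $M=B^k$. Then
\begin{equation}\label{eq:M}
M>\Bigl(\frac{b}{8(m+1)}\Bigr)^m.
\end{equation}

We construct sets $T_j\subset\R$ of $2^j$ points, starting from $T_1=\{\pm1\}$. Given $T_j$, put
\[ E_j=\sum_{i=1}^m\ \prod_{\tau\in T_j}(x_i-\tau x_0)^2. \]
This form has degree $2^{j+1}$ and vanishes simply on $T_j^m$. Choose $\eps_j$ so small that $Z(E_j^{\eps_j})$ bounds disjoint balls around the points of $T_j^m$, lying in the interiors of the balls of the previous level if $j>1$. Then put $T_{j+1}=\{\tau\pm\delta_j:\tau\in T_j\}$, with $\delta_j$ so small that each ball of level $j$ contains $B$ points of $T_{j+1}^m$ in its interior.

There are $M$ balls of level $k$, each containing $B$ points of $\Lambda=T_{k+1}^m$. Let $G=\prod_{j\le k}E_j^{\eps_j}$, multiplied by $x_0$ if $b$ is odd. It is regular, and its degree is less than $2^{k+2}$ and congruent to $b$ modulo $2$.

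\medskip
\noindent\textbf{Claim 1.} For every $A\subset\Lambda$, some form $N_A$ of degree $b-\deg G$ vanishes simply on $A$.

Put $L=2^{k+1}$. Lagrange interpolation on the grid $\Lambda$ gives a form $h_A$ of degree $mL$ that equals $0$ on $A$ and $1$ on $\Lambda\setminus A$ in the chart $x_0=1$. The form $Q^{(m-1)L}E_{k+1}+h_A^2$ vanishes simply on $A$. Its degree is $m2^{k+2}\le b-\deg G$. Multiplying by a power of $Q$ proves the claim. In particular, all the chambers $[G;A]_{be}$ are defined.

\medskip
\noindent\textbf{Claim 2.} The deformation class of $[G;A]_{be}$ depends only on $|A|$.

It is enough to compare $A\cup\{q\}$ and $A\cup\{q'\}$ for $q,q'\in\Lambda\setminus A$. For small $\eps$, the form $G_A=GN_A^\eps$ is regular of degree $b$. By Lemma \ref{lem:bubbles}(2) and Proposition \ref{prop:cross},
\[ [G;A\cup\{q\}]_{be}=[G_A;\{q\}]_{be}\sim[G_A;\{q'\}]_{be}=[G;A\cup\{q'\}]_{be}. \]

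\medskip
\noindent\textbf{Claim 3.} For some $s$, the chambers with $|A|=s$ give at least $(9/5)^M/(BM+1)$ different nesting forests.

A subset $A$ determines a function $\nu$ from the balls of level $k$ to $\{0,\dots,B\}$, which counts the points of $A$ in each ball. Every such function occurs. Their sums take at most $BM+1$ values, so at least $(B+1)^M/(BM+1)$ of them have the same sum $s$.

An isomorphism of nesting forests preserves levels. The forest therefore determines $\nu$ up to an automorphism of its first $k$ levels. The number of these automorphisms is
\[ (B!)^{1+B+\dots+B^{k-1}}\le\bigl((B!)^{1/(B-1)}\bigr)^M\le\Bigl(\frac{B+2}{2}\Bigr)^M, \]
where the last step compares the geometric and arithmetic means of $2,\dots,B$. Since $B\ge8$, we have $2(B+1)/(B+2)\ge9/5$, and the claim follows.

\medskip
Claims 2 and 3, together with \eqref{eq:M}, prove the theorem.
\end{proof}

\begin{remark}
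Take $m=e=3$ and $b$ even, so that the real loci are unions of spheres in $\RP^3$. For such deformation classes the exponent $d^3$ is optimal. By the Smith inequality there are at most $d^3$ spheres. By Alexander's theorem their arrangement is determined by the nesting forest, and there are at most $4^N$ rooted forests with $N$ vertices.
\end{remark}

\subsection{Homological invariants}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Over its real interval, a real deformation is trivialized by the flow of a conjugation-invariant lift of the coordinate vector field. Its real fibers are therefore related by diffeomorphisms that commute with conjugation and preserve the orientation and the class of the polarization. So the two surfaces in Example \ref{ex:odd} or Example \ref{ex:even} have the same equivariant diffeomorphism type and the same homological type. Their real components are nested differently.
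\end{proof}

\begin{thebibliography}{Hem76}

\bibitem[Bih03]{Bih03} F.~Bihan, \emph{Asymptotiques de nombres de Betti d'hypersurfaces projectives r\'eelles}, arXiv:math/0312259.

\bibitem[DK00]{DK00} A.~Degtyarev and V.~Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys \textbf{55} (2000), 735--814.

\bibitem[Fox48]{Fox48} R.~H. Fox, \emph{On the imbedding of polyhedra in $3$-space}, Ann. of Math. (2) \textbf{49} (1948), 462--470.

\bibitem[Hem76]{Hem76} J.~Hempel, \emph{$3$-manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[IK96]{IK96} I.~Itenberg and V.~Kharlamov, \emph{Towards the maximal number of components of a nonsingular surface of degree $5$ in $\RP^3$}, Amer. Math. Soc. Transl. Ser. 2 \textbf{173} (1996), 111--118.

\bibitem[Kha05]{Kha05} V.~Kharlamov, \emph{Overview of topological properties of real algebraic surfaces}, arXiv:math/0502127.

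\bibitem[KK06]{KK06} V.~Kharlamov and Vik.~Kulikov, \emph{Surfaces with DIF $\ne$ DEF real structures}, Izv. Math. \textbf{70} (2006).

\bibitem[Mor75]{Mor75} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[Nik79]{Nik79} V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their geometric applications}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 111--177.

\bibitem[OK00]{OK00} S.~Yu. Orevkov and V.~Kharlamov, \emph{Asymptotic growth of the number of classes of real plane algebraic curves when the degree increases}, Zap. Nauchn. Sem. POMI \textbf{266} (2000), 218--233.

\bibitem[OS20]{OS20} J.~C. Ottem and S.~Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020), 140--158.

\bibitem[Ren15]{Ren15} A.~Renaudineau, \emph{A real sextic surface with $45$ handles}, Math. Z. \textbf{281} (2015), 241--256.

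\bibitem[Sei36]{Sei36} H.~Seifert, \emph{Algebraische Approximation von Mannigfaltigkeiten}, Math. Z. \textbf{41} (1936), 1--17.

\end{thebibliography}

\end{document}
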